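\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{setting}[theorem]{Setting}

\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\mm{{\mathfrak m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}

\title[On the number of moduli of Calabi-Yau threefolds]
{On the number of moduli of\\ smooth Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth Calabi-Yau threefold has fewer than $4\cdot 10^{10}$ complex moduli. In particular, its Euler number exceeds $-8\cdot 10^{10}$.
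\end{abstract}

\maketitle

\section{Introduction}

This article gives an explicit numerical bound that holds for all Calabi-Yau threefolds. Here a \emph{Calabi-Yau threefold} is a smooth complex projective threefold $X$ with $K_X\sim 0$ and $H^1(X,\OO_X)=0$. Its Hodge diamond is determined by the Picard number $\rho(X)=h^{1,1}(X)$ and the number of moduli $h^{2,1}(X)$. Its Euler number is $e(X)=2\rho(X)-2h^{2,1}(X)$.

Mauz~\cite{Ma} showed that Picard number two and a general hypersurface Cox ring leave thirty families. Without assumptions on the equations, finiteness of the number of families is open even in Picard number one. A basic question, going back to Reid and Yau, is how large the topological invariants of $X$ can be.

For toric hypersurfaces both Hodge numbers are at most $491$; see~\cite{KrSk}. The same bound for $h^{2,1}$ appears for elliptic fibrations with a section~\cite{Ta}, and fibered threefolds are bounded~\cite{Gr,EFGMS}. Kanazawa and Wilson~\cite{KaWi} estimate $e(X)$ in terms of the degree of a very ample divisor. Wilson~\cite{Wi} and Li~\cite{Li} prove boundedness once the cubic form and the second Chern class are fixed. Xu~\cite{Xu} bounds $\rho(X)$, by an unspecified constant, when there are finitely many flop chambers; see also Remark~\ref{rem:scope}.

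Our main result needs no assumption on the Picard number, the degree, the Cox ring or the birational geometry of $X$.

\begin{theorem}\label{thm:main}
Every Calabi-Yau threefold $X$ satisfies
\[
h^{2,1}(X)<4\cdot 10^{10},\qquad e(X)>-8\cdot 10^{10}.
\]
\end{theorem}

We derive it from the following alternative. By a \emph{genus one fibration} we mean a dominant rational map onto a surface whose general fiber is an irreducible curve of geometric genus one.

\begin{theorem}\label{thm:alt}
Let $X$ be a Calabi-Yau threefold without genus one fibration. Then at least one of the following holds.
\begin{enumerate}
\item Some Calabi-Yau threefold birational to $X$ carries a nef divisor $G$ with $G^3<7\cdot 10^7$ such that $|G|$ defines a generically finite map. In this case $h^{2,1}(X)<7\cdot 10^9$.
\item Both $\rho(X)$ and $h^{2,1}(X)$ are less than $4\cdot 10^{10}$.
\end{enumerate}
\end{theorem}

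The proof works with a smallest divisor $G$ defining a generically finite map. If $G^3$ is small, we count deformations of a branch divisor. If $G^3$ is large, minimality forces the Seshadri constants of $G$ to be comparable to $\sqrt[3]{G^3}$ outside finitely many curves. Riemann-Roch on $\PP(\Omega_X)$ then bounds $-e(X)$, and the Hodge-Riemann relations on a fourfold in the blown up product $X\times X$ bound $\rho(X)$. The degree $G^3$ cancels from both estimates.

\begin{remark}\label{rem:scope}
We do not prove finiteness of the number of families. We also obtain no explicit bound for $\rho(X)$ in case~(1) or in the presence of a genus one fibration. The constants are presumably far from optimal. A later version of~\cite{Xu}, not consulted for this article, also treats Hodge numbers, and~\cite{UI} relates Hodge ranks to orders of vanishing. We therefore claim no priority for the mere existence of a bound. The contribution is the explicit constant, with a proof that uses no boundedness theorem.
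\end{remark}

\tableofcontents

\section{Background on Calabi-Yau threefolds}

Throughout, $X$ is a Calabi-Yau threefold. Divisors are integral unless stated otherwise, and curves are irreducible. A \emph{model} of $X$ is a Calabi-Yau threefold with a birational map to $X$. Such a map is an isomorphism in codimension one and preserves the Hodge numbers~\cite{Ko1}. We use it to identify divisors and their sections. We refer to~\cite{La} for vanishing theorems, multiplier ideals and $\QQ$-twisted bundles.

For a nef and big divisor $G$ and a point $x\in X$, the Seshadri constant is
\[
\eps(G;x):=\inf_{C\ni x}\frac{G\cdot C}{\mult_x C}.
\]
We write $|G|_{x,t}$ for the set of effective $\QQ$-divisors $D\sim_\QQ G$ with $\mult_xD\ge t$.

\begin{remark}\label{rem:facts}
We use the following known results.
\begin{enumerate}
\item If $|D|$ has no fixed component, then $D$ is nef on some model. Given in addition a nef and big $G$, there is a model on which $G$ is nef and $D$ is non-negative on all $G$-trivial curves. These models are reached by flops, which preserve smoothness~\cite{Ko1,KoMo}.
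\item Effective nef divisors on $X$ are semiample~\cite{KMM}.
\item The function $\eps(G;x)$ takes its maximum $\eps(G)$ at very general points, and $\eps(G)\ge 1/3$; see~\cite{EKL}.
\item Let $x$ be very general and let $V\ni x$ be an irreducible subvariety lying on all members of $|G|_{x,t_0}$. For $t>t_0$, every member of $|G|_{x,t}$ has multiplicity at least $t-t_0$ along $V$; see~\cite{EKL,Na,AmIt}.
\item Let $\Delta$ be an effective $\QQ$-divisor and $C$ a curve of geometric genus $g$. Assume that, near the generic point of $C$, the pair $(X,\Delta)$ is log canonical with non-klt locus $C$. Then $2g-2\le\Delta\cdot C$. This is subadjunction~\cite{Ka}, \cite[Thm.~8.6.1]{Ko2}.
\item Let $V$ be a normal projective variety and $V'$ a general member of an ample base point free linear system. Then $\Cl(V)\to\Cl(V')$ is injective for $\dim V\ge3$ and bijective for $\dim V\ge4$; see~\cite{RaSr}.
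\item Non-zero global sections of $\Sym^k\Omega_X$ have no zeros~\cite{Kob}.
\end{enumerate}
\end{remark}

\begin{construction}\label{constr:family}
Deformations of $X$ are unobstructed, and line bundles deform along with $X$ because $H^2(X,\OO_X)=0$. Hence $X=X_0$ lies in a projective family $(X_u)_{u\in T}$ of Calabi-Yau threefolds over a smooth irreducible variety $T$ whose Kodaira-Spencer map is everywhere bijective. In particular $\dim T=h^{2,1}(X)$.
\end{construction}

We count moduli in two situations. The first count follows the approach via Weierstrass models of~\cite{Gr,Ta}.

\begin{proposition}\label{prop:genusone}
If all $X_u$ in Construction~\ref{constr:family} have a genus one fibration, then $h^{2,1}(X)\le 509$.
\end{proposition}

\begin{proof}
Represent a genus one fibration of $X$ by a morphism $\pi\colon\tilde X\to B$ of smooth projective varieties such that all divisors contracted by $\pi$ to points are exceptional over $X$. Write the Jacobian fibration $J$ as
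\[
y^2=x^3+g_4x+g_6,\qquad g_i\in H^0(B,iM),
\]
with an equation that is minimal along every curve of $B$. After blowing up $B$, the discriminant has normal crossings and the $j$-invariant is a morphism. By Kodaira's canonical bundle formula, $M\sim_\QQ\Delta$ for a klt pair $(B,\Delta)$, and $\pi_*\omega_{\tilde X}=\OO(K_B+M)$ outside finitely many points. Thus the volume form of $X$ yields an effective divisor $\Theta\sim K_B+M$. Sections of multiples of $K_B+M$ pull back to pluricanonical forms on $X$, so $\Theta$ has Iitaka dimension zero.

The minimal model program $B\to B'$ for $(B,\Delta)$ therefore contracts $\Theta$. It factors through the minimal resolution $B''$ of $B'$. On $B''$, the divisor $\Delta''-\Theta''\equiv -K_{B''}$ is anti-nef over $B'$, hence effective by the negativity lemma. As $\Theta''$ is integral and the coefficients of $\Delta''$ are less than one, we get $\Theta''=0$. So $M''\sim-K_{B''}$.

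Since $q(B'')=p_g(B'')=0$ and $-12K_{B''}$ is effective, $B''$ is an Enriques surface or rational. In the first case $J$ depends on at most twelve parameters. In the second case we contract $B''$ onto $\PP^2$ or a Hirzebruch surface $\mathbb F_n$. Minimality along the negative section forces $n\le12$. We have
\[
h^0(\mathbb F_n,-mK)=\sum_{i=-m}^m\max(0,\,2m+1+in),
\]
so $(g_4,g_6)$ depends on at most $165+344=509$ parameters. For $\PP^2$ there are $281$.

Altogether, each $X_u$ dominates a threefold $J$ from one of countably many families of dimension at most $509$, and its volume form is the pullback of a holomorphic $3$-form on a resolution of $J$. Suppose $\dim T>509$. By countability of the components of Hilbert schemes, there is a one-parameter family of such maps $X_u\dashrightarrow J$ in which $J$ is constant and $u$ is not. Along this family the volume forms are flat. This contradicts the injectivity of the Kodaira-Spencer map.
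\end{proof}

\begin{proposition}\label{prop:branch}
Let $G$ be a nef divisor on $X$ such that $|G|$ defines a generically finite map. Then $h^{2,1}(X)\le 92\,G^3+24$.
\end{proposition}

\begin{proof}
Choose four sections of $G$ defining a generically finite map. We have $H^1(X,G)=0$. So $G$ and these sections extend to the family of Construction~\ref{constr:family}, after an \'etale base change. For general $u$ we obtain a resolution $Y_u\to X_u$ and a generically finite morphism $Y_u\to\PP^3$. Let $B_u\subseteq\PP^3$ be the reduced branch divisor of its Stein factorization.

Only finitely many covers of given degree are branched along a given divisor. Moreover, a Calabi-Yau threefold has countably many models, each occurring for countably many $u$. Hence $u\mapsto B_u$ has countable fibers and is immersive at a general $u$. Fix such a $u$, set $Y:=Y_u$ and write $H$ for all pullbacks of the hyperplane class.

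Let $\tilde B_i$ be resolutions of the components of $B_u$, chosen simultaneously near $u$. A tangent vector to $T$ at $u$ gives a normal vector field along $\tilde B_i\to\PP^3$. Contracting it with a generator of $\omega_{\PP^3}(4)$ yields a section of $K_{\tilde B_i}+4H$. If all these sections vanish, then $B_u$ does not move to first order. Thus
\[
h^{2,1}(X)\le\sum_i h^0(\tilde B_i,K_{\tilde B_i}+4H).
\]
For each $i$, choose a component of the ramification divisor on $Y$ dominating the $i$-th component of $B_u$, and let $R$ be their sum. The right-hand side is at most $h^0(\omega_R(4H))$. The ramification divisor belongs to $|K_Y+4H|$, and $H^1(Y,K_Y+4H)=0$. Since $K_Y$ is exceptional over $X_u$, semicontinuity gives
\[
h^0(\omega_R(4H))\le h^0(Y,K_Y+R+4H)\le h^0(Y,2K_Y+8H)\le h^0(X,8G).
\]
Riemann-Roch says $h^0(8G)=84\,G^3+8h^0(G)$. Finally $h^0(G)\le G^3+3$, as the image of $|G|$ is a non-degenerate threefold of degree at most $G^3$.
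\end{proof}

\section{Constraints on minimal divisors}

In this section we choose the polarization and bound its degree in terms of its Seshadri constant.

\begin{setting}\label{set:min}
Assume that $X$ has no genus one fibration. Fix an ample divisor $A$ and put $\deg D:=A^2\cdot D$. Among all divisors whose linear system defines a generically finite map, let $G$ be one of least degree. Then $|G|$ has no fixed component. We pass to a model on which $G$ is nef, keeping the function $\deg$. Set
\[
d:=G^3,\qquad \eps:=\eps(G).
\]
Let $\tau$ be the supremum of all $\lambda$ such that $G-\lambda F$ is pseudoeffective for some prime divisor $F$.
\end{setting}

\begin{lemma}\label{lem:tau}
Situation as in Setting~\ref{set:min}. If $\eps>4$, then $\tau\le\eps/(\eps-4)$.
\end{lemma}

\begin{proof}
Otherwise we find a prime divisor $F$, a rational number $\lambda>\eps/(\eps-4)$ and an effective $\QQ$-divisor $D\equiv G-\lambda F$. Then
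\[
G-F\equiv(1-\lambda^{-1})G+\lambda^{-1}D,\qquad (1-\lambda^{-1})\eps>4.
\]
Blow up a very general point $x\notin D$. By Nadel vanishing, $|K_X+G-F|=|G-F|$ separates $1$-jets at $x$. This contradicts the choice of $G$.
\end{proof}

The next proof follows the gap arguments of~\cite{HwKe,Na,AmIt}.

\begin{lemma}\label{lem:gap}
Situation as in Setting~\ref{set:min}. For every rational $t>2\eps$ there are a prime divisor $F$ with $\dim|F|\ge1$ and a number $\lambda\ge0$ such that $G-\lambda F$ is pseudoeffective and $d\le t^3+3t^2\lambda$.
\end{lemma}

\begin{proof}
Let $x$ be very general and let $w$ be the supremum of all $t'$ with $|G|_{x,t'}\ne\emptyset$. If $w\le t$, then $d\le t^3$ and we take $\lambda=0$. So assume $w>t$.

We claim that the base locus of $|G|_{x,t}$ contains a divisor through $x$. Suppose not. Fix a rational $t_0$ with $\eps<t_0<t/2$ and call a curve $C$ \emph{short at $y$} if $G\cdot C<t_0\mult_yC$. Let $C$ be short at $x$. It lies on all members of $|G|_{x,t_0}$. By Remark~\ref{rem:facts}~(4), all members of $|G|_{x,t}$ have multiplicity at least $t-t_0>t_0$ along $C$. Moreover $C$ is a component of their base locus.

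Choose a smooth point $y\in C$ that is very general in $X$ and lies on no other component of the base locus. Every curve short at $y$ lies in the base locus and thus equals $C$. Since such a curve exists, $G\cdot C<t_0$ holds, and $C$ is the only curve through $y$ with this property. As $y$ is very general, $C$ is a general fiber of a rational map onto a surface.

Let $D$ be the average of many general members of a linear subsystem of $|G|_{x,t}$ with the same base locus. Its log canonical threshold $c$ at the generic point of $C$ is at most $2/(t-t_0)$, and $(X,cD)$ is klt off the base locus. By Remark~\ref{rem:facts}~(5), the genus $g$ of $C$ satisfies $2g-2\le c\,G\cdot C<2$. As $X$ is not uniruled, $g=1$. This contradicts Setting~\ref{set:min} and proves the claim.

Let $F\ni x$ be a prime divisor in the base locus. It moves in a family because $x$ is very general, hence in a linear system because $H^1(X,\OO_X)=0$. Take $m$ with $tm$ integral. By Remark~\ref{rem:facts}~(4), a section of $mG$ of order $j>tm$ at $x$ vanishes to order at least $j-tm$ along $F$. So $G-\lambda F$ is pseudoeffective for $\lambda:=w-t$. Moreover, the leading form of such a section is divisible by a fixed form of degree at least $j-tm$. Counting leading forms gives
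\[
h^0(mG)\le\binom{tm+3}{3}+\lambda m\binom{tm+2}{2}.
\]
The assertion follows for $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:K3}
Let $L$ be a nef and big divisor on a K3 surface or an abelian surface. Then every effective $\QQ$-divisor $D\equiv L$ has multiplicity at most $21L^2$ at each point.
\end{lemma}

\begin{proof}
Write $D=\sum m_iC_i+\sum n_jR_j$ with $c_i:=L\cdot C_i\ge1$ and $L\cdot R_j=0$. Then $\sum m_ic_i=L^2$. By adjunction and the Hodge index theorem, a point of multiplicity $m$ on $C_i$ satisfies $m(m-1)\le C_i^2+2\le c_i^2+2$, hence $m\le 2c_i$. So the first sum contributes at most $2L^2$.

The $R_j$ form an ADE configuration of rank at most $19$. Let $v_i$ be the orthogonal projection of $C_i$ to their span. The Hodge index theorem gives $-v_i^2\le c_i^2+2\le 3c_i^2$. Therefore $\sum n_jR_j=-\sum m_iv_i$ has length at most $\sqrt3L^2$. The diagonal entries of the inverse Cartan matrix are at most $30$, so $n_j\le\sqrt{90}L^2$. At most two of the $R_j$ pass through any point, and $2+2\sqrt{90}<21$.
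\end{proof}

\begin{proposition}\label{prop:degree}
Situation as in Setting~\ref{set:min}.
\begin{enumerate}
\item If $\eps\le200$, then $d<7\cdot10^7$.
\item If $\eps>200$, then $d<8.07\,\eps^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:gap} gives $d\le8\eps^3+12\eps^2\tau$. Together with Lemma~\ref{lem:tau}, this settles all cases with $\eps\ge5$. For $\eps<5$, apply Lemma~\ref{lem:gap} with $t=10$, so that $d\le1000+300\lambda$. It suffices to show $\lambda\le18900$. Suppose the contrary.

If $F$ is big, then $|13F|$ defines a generically finite map by Remark~\ref{rem:facts}~(1), (3) and Kawamata-Viehweg vanishing. Minimality of $G$ gives $\lambda\le13$; a contradiction. So $F$ is not big. On a model where $F$ is nef, it defines a fibration. The base is not a surface by Setting~\ref{set:min}. Hence $|F|$ is a pencil whose general member is a general fiber.

By Remark~\ref{rem:facts}~(1) we may assume that $G$ is nef and $F$ is non-negative on the $G$-trivial curves. Intersecting $G-\lambda F$ with $G^2$ and with $G\cdot F$ shows
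\[
G^2\cdot F\le d/\lambda<301,\qquad 0\le G\cdot F^2\le G^2\cdot F/\lambda<1.
\]
So all base curves of $|F|$ are $G$-trivial, and $F$ is nef. Thus $|F|$ defines a morphism $X\to\PP^1$. Its general fiber is a K3 surface or an abelian surface, on which $G$ restricts to a nef and big divisor $L$ with $L^2\le300$.

Choose a rational $\lambda'$ with $18900<\lambda'<\lambda$ and an effective $\QQ$-divisor $D\equiv G-\lambda'F$. Then
\[
G-3F\equiv(1-3/\lambda')G+(3/\lambda')D.
\]
By Lemma~\ref{lem:K3}, the last summand has multiplicity less than one at all points of a general fiber, so its multiplier ideal is trivial there. By Nadel vanishing, $H^0(G-F)$ maps onto $H^0(F_1,G)\oplus H^0(F_2,G)$ for general fibers $F_1,F_2$. Hence $|G-F|$ maps $F_1$ and $F_2$ onto distinct surfaces and defines a generically finite map. This contradicts the choice of $G$.
\end{proof}

\section{Constructing symmetric differentials}

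We now spread the positivity of $G$ from very general points to the complement of finitely many curves. The tool is a Wronskian determinant at two points.

\begin{construction}\label{constr:wronski}
Let $G$ be nef and big. Let $Y\to X\times X$ be the blow-up of the diagonal, $E=\PP(\Omega_X)$ its exceptional divisor and $G_1,G_2$ the two pullbacks of $G$. Each point of $Y$ defines a subscheme $\zeta\subseteq X$ of length two. These subschemes are local complete intersections. So, for $k,m\ge1$, the spaces $H^0(\OO(mG)\otimes\OO/I_\zeta^k)$ form a vector bundle $Q$ on $Y$ of rank $2r$, where $r:=\binom{k+2}{3}$. We have
\[
\det Q=\tfrac l2(G_1+G_2)-nE,\qquad l:=2mr,\qquad n:=\tfrac12 r(k+1).
\]
Indeed, off $E$ the bundle $Q$ is a sum of two jet bundles, and $K_X\sim0$. It remains to determine $n$. At a point of $E$ we have $I_\zeta=(z_1^2,z_2,z_3)$ in suitable coordinates. The monomials $z_1^{i+2a}z_2^bz_3^c$ with $i\le1$ and $a+b+c<k$ form a basis of the fiber of $Q$. Each of $a,b,c$ has mean value $(k-1)/4$. So the degree of $Q$ on a line in a fiber of $E\to X$ is
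\[
\sum\Bigl(i+2a-\frac{b+c}2\Bigr)=\frac{r(k+1)}2.
\]
\end{construction}

\begin{lemma}\label{lem:generate}
In Construction~\ref{constr:wronski}, assume $m\delta>2k+4$, and let $x,y\in X$ be points at which $G$ has Seshadri constant at least $\delta$.
\begin{enumerate}
\item The line bundle $\det Q$ has no base point over $(x,y)$.
\item The restrictions to $E$ of its sections, regarded as sections of $\Sym^n\Omega_X(lG)$, generate this bundle at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kawamata-Viehweg vanishing, $H^0(mG)$ maps onto $\OO/\mm_x^{2k}$ and, for $x\ne y$, onto $\OO/\mm_x^k\oplus\OO/\mm_y^k$. So it generates $Q$ over $(x,y)$, which gives~(1). The image of $\bigwedge^{2r}H^0(mG)$ in $\Sym^n\Omega_{X,x}$ is that of $\bigwedge^{2r}(\OO/\mm_x^{2k})$. It is non-zero and invariant under linear coordinate changes. Irreducibility of $\Sym^n$ gives~(2).
\end{proof}

For a curve $C\subseteq X$ with normalization $\nu\colon\tilde C\to X$, let $\mu_1\ge\mu_2\ge\mu_3$ be the Harder-Narasimhan slopes of $\nu^*\Omega_X$, repeated according to rank. They sum to zero. We set $\mu:=(\mu_1,\mu_2,\mu_3)$ and $b(C):=\mu_1-\mu_3$.

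\begin{lemma}\label{lem:slopes}
Assume $b:=b(C)>0$. Let $p\in\tilde C$ and $x:=\nu(p)$. Let $e_1,e_2,e_3$ be a frame of $\Omega_X$ near $x$ whose value at $x$ is adapted to the Harder-Narasimhan filtration at $p$, with $e_i$ of slope $\mu_i$. If a global section of $\Sym^n\Omega_X(lG)$ is written near $x$ as $\sum f_\alpha e^\alpha$, then
\[
b\cdot\mult_xf_\alpha\ \ge\ -\alpha\cdot\mu-l\,G\cdot C\qquad\text{for all }\alpha.
\]
\end{lemma}

\begin{proof}
Give the germ $\sum f_\alpha e^\alpha$ the weight $\min(b\mult_xf_\alpha+\alpha\cdot\mu)$. Since $b+\mu_j\ge\mu_i$ for all $i,j$, the weight does not depend on the adapted frame. Let $\mathcal J$ be the pullback to $\tilde C$ of a jet bundle of $\Sym^n\Omega_X(lG)$ of high order. The jets of germs of weight at least $c:=-l\,G\cdot C$ form a subbundle $\mathcal J'$. Filtering $\mathcal J/\mathcal J'$ by the order $j$ of the jets gives the graded pieces
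\[
\Sym^j\nu^*\Omega_X\otimes V_j\otimes\nu^*\OO(lG),
\]
where $V_j$ is the quotient of $\Sym^n\nu^*\Omega_X$ by the part of its Harder-Narasimhan filtration of slope at least $c-bj$. All slopes of such a piece are less than $j\mu_1-bj\le0$. Hence $\mathcal J/\mathcal J'$ has no non-zero section, and the jet of the given section lies in $\mathcal J'$.
\end{proof}

\begin{proposition}\label{prop:codimtwo}
Situation as in Setting~\ref{set:min}. If $\eps>200$, then there is a closed subset $Z\subseteq X$ of dimension at most one such that
\begin{enumerate}
\item $b(C)\le 200\,G\cdot C/\eps$ for every curve $C\not\subseteq Z$,
\item $\eps(G;x)\ge\eps/250$ for every point $x\notin Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Run Construction~\ref{constr:wronski} with $m$ large and $k$ maximal subject to $m\eps>2k+4$. Then $n\to\infty$ and $l/n\to8/\eps$. All error terms below refer to $m\to\infty$ and are independent of the curves and points considered.

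Set $R:=\binom{n+2}2$. By Lemma~\ref{lem:generate}~(2), there are sections $\sigma_1,\dots,\sigma_R$ of $\det Q$ whose restrictions to $E$ generically form a basis of $\Sym^n\Omega_X(lG)$. Their determinant is a non-zero section $\Phi$ of $lRG$. Define
\[
Z:=\{x\in X;\ \mult_x\Phi\ge0.042\,nR\}.
\]
By Lemma~\ref{lem:tau}, the order of $\Phi$ along any prime divisor is at most
\[
\tau lR\le\Bigl(\frac8{\eps-4}+o(1)\Bigr)nR<0.041\,nR.
\]
Thus $\dim Z\le1$.

We prove~(1). Let $C$ be a curve with $b:=b(C)>200\,G\cdot C/\eps$. Consider the linear function $y(\alpha):=-\alpha\cdot\mu/b$ on the standard triangle. It has mean value zero, so $\max(y,0)$ and $\max(-y,0)$ have the same mean value. Up to sign, the values of $y$ at the vertices are $u$, $1-2u$, $u-1$ with $1/2\le u\le2/3$. So this common mean value is
\[
\frac{u^3}{3(3u-1)}\ \ge\ \frac1{12}.
\]
Lemma~\ref{lem:slopes} now shows that every $x\in C$ satisfies
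\[
\mult_x\Phi\ \ge\sum_{|\alpha|=n}\max\Bigl(0,\ y(\alpha)-\frac{l\,G\cdot C}{b}\Bigr)\ \ge\ \Bigl(\frac1{12}-\frac8{200}-o(1)\Bigr)nR.
\]
Since $1/12-8/200>0.043$, we conclude $C\subseteq Z$.

We prove~(2). Suppose that $x\notin Z$ lies on a curve $C$ with $G\cdot C<\eps h/250$, where $h:=\mult_xC$. Let $C'\subseteq Y$ be the strict transform of $\{x\}\times C$. Then $E\cdot C'=h$ and
\[
\det Q\cdot C'=\tfrac l2\,G\cdot C-nh\le-0.98\,nh.
\]
The sheaf $\Omega_Y$ embeds into the pullback of $\Omega_{X\times X}$ twisted by $E$. By~(1), its slopes on the normalization of $C'$ are therefore at most $b(C)+h\le1.8\,h$. If $\sigma_i$ has multiplicity $j$ along $C'$, then its leading term is a non-zero section of the pullback of $\Sym^j\Omega_Y\otimes\det Q$ to that normalization. This forces $j\ge0.98\,n/1.8>0.54\,n$.

Consequently, all $\sigma_i|_E$ have multiplicity at least $0.54\,n$ at a point of $C'\cap E$. Choose a frame of $\Omega_X$ such that $e_2,e_3$ vanish at this point. Then the coefficient of $e^\alpha$ in $\sigma_i|_E$ has multiplicity at least $0.54\,n-\alpha_2-\alpha_3$ at $x$. Summing over $\alpha$ gives
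\[
\mult_x\Phi\ge\bigl(0.54^3/3-o(1)\bigr)nR>0.05\,nR.
\]
This contradicts $x\notin Z$.
\end{proof}

\section{Inequalities for the Euler number and the Picard number}

The two estimates of this section do not use minimality. The first one is in the spirit of~\cite{KaWi}, where global generation of $\Omega_X(2H)$ for a very ample $H$ is used.

\begin{proposition}\label{prop:euler}
Let $G$ be nef and big, $d:=G^3$ and $a>0$. Assume that $G\cdot C>0$ and $b(C)\le a\,G\cdot C$ hold for all but finitely many curves $C$. Then
\[
c_2(X)\cdot G\le6a^2d,\qquad -e(X)\le20a^3d.
\]
\end{proposition}

\begin{proof}
Let $|qG|$ be base point free and $S$ a general member. Then $G|_S$ is ample and $\Omega_X|_S\langle aG\rangle$ is nef. By continuity we may increase $a$ slightly, so that $a$ is rational and this twisted bundle is ample. Let $\xi$ be the tautological class of $\PP(\Omega_X)$ and $c:=c_2(X)\cdot G$. We have
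\[
(\xi+aG)^4\cdot G=6a^2d-c,\qquad(\xi+aG)^5=10a^3d-5ac-e(X).
\]
The first number is positive, which is the first assertion.

For large and divisible $k$, set $\mathcal S:=\Sym^k\Omega_X(akG)$. By Fujita vanishing, $\mathcal S(iS)|_S$ has no higher cohomology for any $i\ge0$. So $H^2(X,\mathcal S)$ injects into $H^2(X,\mathcal S(iS))$. The latter vanishes for large $i$, because the morphism given by $|qG|$ has fibers of dimension at most one. Thus $\chi(\mathcal S)\le h^0(\mathcal S)$. By Remark~\ref{rem:facts}~(7), no non-zero section of $\mathcal S$ vanishes along $S$ to order greater than $ak/q$. Hence
\[
\chi(\mathcal S)\le(ak/q+1)\,h^0(S,\mathcal S|_S).
\]
Comparing the coefficients of $k^5$ gives $10a^3d-5ac-e(X)\le5a(6a^2d-c)$. This is the second assertion.
\end{proof}

For the Picard number we need Hodge-Riemann relations for a semiample class. The following statement is a variant of results in~\cite{dCM}; we include a direct proof.

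\begin{lemma}\label{lem:HR}
Let $W$ be a smooth projective fourfold with $H^1(W,\OO_W)=0$. Let $f$ be a birational morphism from $W$ onto a projective variety, $\omega$ the pullback of an ample $\QQ$-divisor and $\eta$ an ample class on $W$. Denote by $K_i\subseteq N^1(W)_\RR$ the span of the prime divisors whose image has dimension $i$. If $\alpha\in H^4(W,\RR)$ is a real combination of algebraic classes with $\alpha\omega\equiv0$, then
\[
\alpha^2\ \ge\ -\sup_{0\ne F\in K_0}\frac{(\alpha\eta F)^2}{-\eta^2F^2},
\]
where the supremum is zero if $K_0=0$.
\end{lemma}

\begin{proof}
Consider the bilinear forms on $N^1(W)_\RR$ given by $\eta^2$, $\omega\eta$ and $\omega^2$. Cutting down to surfaces shows that they are negative definite on $K_0$, $K_1$ and $K_2$, respectively. The radical of the last form is $K_0\oplus K_1$. Indeed, by the Hodge index theorem, a divisor in the radical is numerically trivial, hence torsion, on a general surface cut out by multiples of $\omega$. By Remark~\ref{rem:facts}~(6) its class lies in $K_0\oplus K_1\oplus K_2$, and its component in $K_2$ must vanish. Fix a complement $K'$ of the radical.

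For $t>0$ set $\omega_t:=\omega+t\eta$. Let $D_t\in N^1(W)_\RR$ solve $D_t\omega_t^2\equiv\alpha\omega_t\equiv t\alpha\eta$. Numerical and homological equivalence agree for curves, so $\alpha-D_t\omega_t$ is primitive for $\omega_t$. The Hodge-Riemann relations give $\alpha^2\ge D_t^2\omega_t^2$.

Choose bases of $K'$, $K_1$, $K_0$ and multiply them by $1$, $t^{-1/2}$, $t^{-1}$, respectively. For $t\to0$, the matrix of the form $\omega_t^2$ converges to an invertible block diagonal matrix with blocks $\omega^2$, $2\omega\eta$, $\eta^2$. The linear form $t\alpha\eta$ converges to zero on the first two blocks and to $\alpha\eta$ on the third. So $D_t^2\omega_t^2$ converges to the right-hand side of the assertion.
\end{proof}

\begin{proposition}\label{prop:picard}
Let $G$ be nef and big, $d:=G^3$ and $s>0$. Assume $\eps(G;x)\ge4s$ for all $x$ outside a closed subset $Z\subseteq X$ of dimension at most one. Then
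\[
\rho(X)\le5+\frac{c_2(X)\cdot G}{s}+\frac{4d}{s^3}.
\]
\end{proposition}

\begin{proof}
By continuity and homogeneity, we may assume that $G$ is ample, $s$ is rational and $\eps(G;x)\ge\delta>4s$ outside $Z$. Put $c:=c_2(X)\cdot G$ and $\rho:=\rho(X)$.

\medskip\noindent\emph{Step 1: the fourfold.}
Let $S\in|qG|$ be a general very ample divisor. Let $Y_S\subseteq Y$ be the preimage of $S\times X$; it is the blow-up of $S\times X$ along the diagonal copy of $S$. Let $\Sigma\subseteq Y_S$ be the preimage of $((S\cap Z)\times X)\cup(S\times Z)$. It has dimension at most three. Set
\[
\omega:=G_1+G_2,\qquad N:=\omega-sE.
\]
In Construction~\ref{constr:wronski} we can achieve $m\delta>2k+4$ and $2n/l=(k+1)/(2m)>s$. Then $N$ is a positive combination of $\det Q$ and an ample class. By Lemma~\ref{lem:generate}~(1), a multiple of $N$ embeds $Y_S\setminus\Sigma$. Let $W$ be a resolution of a general member of this system, isomorphic to it outside $\Sigma$.

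Apply Remark~\ref{rem:facts}~(6) to the normalized image of $Y_S$. It follows that $\Pic(W)$ is generated by $\Pic(Y_S)$ and the prime divisors mapping into $\Sigma$. In particular $\Pic(W)$ is finitely generated, so $H^1(W,\OO_W)=0$.

\medskip\noindent\emph{Step 2: two primitive classes.}
On $Y_S$ we have $G_1E=G_2E$, $G_1^3=0$ and
\[
G_1^2G_2^3=qd^2,\qquad G_1^2E^3=qd,\qquad G_1E^4=0,\qquad E^5=-qc.
\]
By the Hodge index theorem there are $D_1,\dots,D_{\rho-1}\in N^1(X)_\RR$ with $D_iG^2=0$ and $D_iD_jG=-\delta_{ij}$. Denote by $p_1,p_2\colon Y_S\to X$ the projections and set
\[
P:=\sum_i p_1^*D_i\cdot p_2^*D_i,\qquad
\beta:=E^2+\frac2sG_1E+\frac{2s}d\,(G_1G_2-G_1^2).
\]
We compute
\[
P\omega N=0,\qquad \beta\omega N=-2s\,G_1E^3+\frac{2s}d\,(G_1^2G_2^2+G_1G_2^3).
\]
Both $d\,G_1E^3$ and $G_1^2G_2^2+G_1G_2^3$ vanish on $E$. On the pullback of a divisor $D$ from either factor of $S\times X$, both take the value $d\,(D|_S\cdot G|_S)$. Hence $\beta\omega N\equiv0$.

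Next, $P\omega$ and $\beta\omega$ vanish on the three-dimensional components of $\Sigma$. Over $\{x\}\times X$ this holds because all classes pulled back by $p_1$ vanish. Over $S\times C$, with a curve $C\subseteq Z$, it holds because $G_1E$, $G_2^2$, $G_1\cdot p_1^*D_i$ and $G_2\cdot p_2^*D_i$ are numerically trivial there. By Step~1, every linear combination $\alpha$ of $P$ and $\beta$ thus satisfies $\alpha\omega\equiv0$ on $W$.

\medskip\noindent\emph{Step 3: positivity.}
We apply Lemma~\ref{lem:HR} to $W\to S\times X$ and $\eta:=A+tA'$, where $A$ is ample on $Y_S$ and $A'$ is ample on $W$. Write $F\in K_0$ as $F=\sum y_iF_i$ with prime divisors $F_i$. Their images in $Y_S$ have dimension at most two, so $\alpha AF=0$. Let $\|F\|^2$ be the sum of the $y_i^2$ over those $i$ for which this image is a surface. The other $F_i$ contribute neither to $\alpha A'F$ nor to $A^2F^2$. The forms $AA'$ and $A'^2$ are negative semidefinite on $K_0$. So there are constants $\kappa_1,\kappa_2>0$ with
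\[
|\alpha\eta F|\le\kappa_1t\,\|F\|,\qquad-\eta^2F^2\ge-A^2F^2\ge\kappa_2\|F\|^2.
\]
Letting $t\to0$, we obtain $\alpha^2\ge0$ on $W$. In other words, $\alpha\mapsto\alpha^2N$ is positive semidefinite on the span of $P$ and $\beta$.

The restriction of $P$ to the diagonal copy of $S$ has degree $-q(\rho-1)$. With the intersection numbers from Step~2 we find
\[
P^2N=q(\rho-1),\qquad P\beta N=qs(\rho-1),\qquad\beta^2N=q\Bigl(sc+\frac{4d}s+4s^2\Bigr).
\]
The Cauchy-Schwarz inequality gives $s^2(\rho-1)\le sc+4d/s+4s^2$, as claimed.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:alt}}

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
We work in Setting~\ref{set:min} and distinguish two cases.

\medskip\noindent\emph{Case $\eps\le200$.}
Proposition~\ref{prop:degree} gives $d<7\cdot10^7$. Proposition~\ref{prop:branch} then gives $h^{2,1}(X)\le92d+24<7\cdot10^9$. So~(1) holds.

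\medskip\noindent\emph{Case $\eps>200$.}
Here $d<8.07\,\eps^3$. By Proposition~\ref{prop:codimtwo}, we may apply Proposition~\ref{prop:euler} with $a=200/\eps$ and Proposition~\ref{prop:picard} with $s=\eps/1000$. This yields
\begin{align*}
-e(X)&\le20\cdot200^3\cdot8.07<1.3\cdot10^9,\\
\rho(X)&\le5+(6\cdot200^2\cdot1000+4\cdot1000^3)\cdot8.07<3.5\cdot10^{10}.
\end{align*}
Hence $h^{2,1}(X)=\rho(X)-e(X)/2<3.6\cdot10^{10}$, and~(2) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $h^{2,1}(X)>509$. By Proposition~\ref{prop:genusone}, some deformation $X_u$ of $X$ has no genus one fibration. It has the same Hodge numbers as $X$, so Theorem~\ref{thm:alt} gives $h^{2,1}(X)<4\cdot10^{10}$. Finally, $e(X)>-2h^{2,1}(X)$.
\end{proof}

\end{document}
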